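\documentclass[11pt]{article}

\usepackage{amssymb,latexsym,amsmath}

\title{Morita equivalence of quantized cotangent bundles\\
over projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\Pic}{\mathsf{Pic}}
\newcommand{\NS}{\mathsf{NS}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Spec}{\operatorname{Spec}}
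\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Lot}{\otimes^{L}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newenvironment{proof}{{\sc Proof:}}{{\hspace*{\fill} $\square$\\}}
\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ and $Y$ be smooth projective complex varieties, and let
$\cD_{X,c}$ be the quantization of $T^*X$ in a magnetic field of class
$c$, that is, the sheaf of $c$-twisted differential operators. We prove
that $\cD_{X,c}$ is Morita equivalent to $\cD_Y$ if and only if $X$ is
isomorphic to $Y$ and $c$ is integral. In particular, a smooth
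projective variety is determined by its abelian category of
$\cD$-modules. The theorem is a version, at a nonzero value of Planck's
constant, of the relation between Morita equivalence of formal star
products and Dirac's quantization condition.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Morita equivalence decides when two algebras of quantum observables
have the same representation theory. In formal deformation quantization
it is well understood. Bursztyn and Waldmann showed that star products
on a symplectic manifold are Morita equivalent exactly when their
characteristic classes agree up to a symplectomorphism and an integral
class \cite{BW}, and with Dolgushev they treated Poisson manifolds
\cite{BDW}. On a cotangent bundle the criterion has a physical meaning.
Switching on a magnetic field leaves the Morita class unchanged
precisely when the field satisfies Dirac's condition
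\cite[Sect.~4.2]{BW}.

These results concern algebras over $\CC[[\lambda]]$. They rest on the
possibility of setting $\lambda=0$, which turns an equivalence bimodule
into a line bundle and shows at once that the two phase spaces are the
same. In this paper we give up the formal parameter. On functions that
are polynomial in the momenta, the magnetic star products of
\cite{BNPW} can be evaluated at a nonzero value of $\lambda$, and they
become algebras of twisted differential operators. A Morita equivalence
between such algebras need not respect any classical limit, as the
Fourier transform shows. It is then no longer clear that the Morita
class remembers the configuration space.

We settle this question for compact configuration spaces in the
algebraic category. Let $X$ and $Y$ be smooth projective complex
varieties, and let $\cD_{X,c}$ be the sheaf of differential operators
on $X$ twisted by a class $c\in H^2(X,\CC)$. Our main result,
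Theorem~\ref{thm:main}, is
\begin{equation}
\label{eq:main}
\Mod(\cD_{X,c})\simeq\Mod(\cD_Y)
\quad\Longleftrightarrow\quad
X\cong Y\ \text{ and }\ c\ \text{ is integral}.
\end{equation}
For $c=0$ this says that $X$ can be recovered from the abelian category
of $\cD_X$-modules, as it can from the category of $\cO_X$-modules by
Gabriel's theorem \cite{Gab}.

Gabriel's method is not available here, because the points of $X$ are
not visible in $\Mod(\cD_X)$. Already for $X=\PP^1$, Dixmier's
automorphisms of the ring of global differential operators \cite{Dix}
give self-equivalences that send delta functions to Gaussians. Instead
we reduce the equivalence bimodule modulo a large prime. There it
becomes the kernel of a derived equivalence between cotangent bundles,
and it defines a birational map between them. Exactness is lost in this
reduction, so the map could be a flop. The main step is to exclude this
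with a positivity property that holds in characteristic zero. An
equivalence of \emph{abelian} categories preserves simple modules on
products, and Mochizuki's hard Lefschetz theorem for simple holonomic
modules \cite{Moc} then forces it to preserve the ample cone. The
algebraic index theorem connects the two halves of the argument.

The corresponding question for derived categories was raised by Orlov,
and it has a positive answer for abelian varieties by work of Arinkin
and Favero \cite{Fav}. In general the derived category does not
determine $X$, see Section~\ref{sec:limits}. For $\PP^1$ the Morita
classification of all twists is due to Hodges \cite{Hod}. The use of
reduction modulo $p$ to extract symplectomorphisms from isomorphisms of
rings of differential operators goes back to Tsuchimoto \cite{Tsu} and
to Belov-Kanel and Kontsevich \cite{BKK}. It was developed by Bitoun
\cite{Bit} and Dodd \cite{Dodd}, and Tikaradze used it to show that
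smooth \emph{affine} varieties with Morita equivalent rings of
differential operators have isomorphic cotangent bundles \cite{Tik}.
Our last step, from a correspondence that preserves ample classes to an
isomorphism, follows the pattern of Matsusaka and Mumford \cite{MM} and
of Huybrechts \cite{Huy03}. We do not classify pairs of twists that are
both nonintegral. For such pairs the evident extension of
\eqref{eq:main} is false.

Section~\ref{sec:prelim} introduces twisted differential operators and
establishes the basic properties of equivalence bimodules.
Section~\ref{sec:result} contains the proof of \eqref{eq:main}.
In Section~\ref{sec:applic} we return to magnetic monopoles and show by
examples that the hypotheses are needed. Two appendices state the
results that we quote: Appendix~\ref{app:hol} those on holonomic
modules, and Appendix~\ref{app:cyc} those on cyclic homology.

\section{Preliminaries}
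\label{sec:prelim}

\subsection{Twisted differential operators and Morita equivalence}

Unless stated otherwise, varieties are smooth, connected and projective
over $\CC$. We write $H^*(X)$ for complex cohomology, identified with
algebraic de Rham cohomology. The span over $\QQ$ of the first Chern
classes of line bundles is $\NS(X)_\QQ\subset H^2(X)$. For standard
facts on $\cD$-modules we refer to \cite{BB,HTT}.

A sheaf of \emph{twisted differential operators} on $X$ is a filtered
sheaf of algebras whose associated graded Poisson algebra is the sheaf
of functions on $T^*X$. These sheaves are classified by
\[
\mathbb H^2(X,\Omega^{\ge1}_X)=F^1H^2(X)\subset H^2(X),
\]
and we write $\cD_{X,c}$ for the one with class $c$. The differential
operators acting on a line bundle $L$ have class $c_1(L)$, and
$\cD_X=\cD_{X,0}$. By the Lefschetz theorem on $(1,1)$-classes,
$c\in F^1H^2(X)$ is integral if and only if it is the Chern class of a
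line bundle.

For such a sheaf $\cA$, let $\Mod(\cA)$ be the category of
quasi-coherent left $\cA$-modules.

\begin{definition}
Two sheaves of twisted differential operators $\cA$ on $X$ and $\cB$ on
$Y$ are \emph{Morita equivalent} if there is a $\CC$-linear equivalence
$\Mod(\cA)\simeq\Mod(\cB)$.
\end{definition}

The coherent modules are the noetherian objects of $\Mod(\cA)$, and
$\Mod(\cA)$ is their ind-completion. One may therefore use coherent
modules in this definition as well. Groups $\Ext^i$ computed in
$\Mod(\cA)$ agree with those computed among all sheaves of
$\cA$-modules. The bounded complexes of coherent modules form the thick
subcategory generated by the modules $\cA\otimes_{\cO}F$, with $F$ a
vector bundle. By Quillen's theorem \cite[\S6]{Qui}, the map
$F\mapsto\cA\otimes_\cO F$ identifies $K_0(X)$ with the Grothendieck
group of coherent $\cA$-modules.

\subsection{Equivalence bimodules}
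\label{sec:bimod}

Let $\Phi:\Mod(\cA)\to\Mod(\cB)$ be an equivalence, with inverse
$\Psi$. Let $T$ be a smooth variety, and let $\cR$ be either $\cO_T$ or
a sheaf of twisted differential operators on $T$. If $T$ is affine, a
module over $\cA\boxtimes\cR$ is an object of $\Mod(\cA)$ with an
action of $\cR(T)$. Since $\Phi$ commutes with colimits, it commutes
with localization in $T$. So for every $T$ it induces an equivalence of
abelian categories
\[
\Phi_T:\Mod(\cA\boxtimes\cR)\longrightarrow\Mod(\cB\boxtimes\cR).
\]
Let $\Delta_\cA$ be $\cA$, regarded as a module over
$\cA\boxtimes\cA^\op$ on $X\times X$. The \emph{equivalence bimodules}
of $\Phi$ and $\Psi$ are
\[
K=\Phi_X(\Delta_\cA)\in\Mod(\cB\boxtimes\cA^\op),\qquad
K'=\Psi_Y(\Delta_\cB)\in\Mod(\cA\boxtimes\cB^\op).
\]
We write $K\circ M=R\pr_*(K\Lot_\cA M)$ for convolution, where $\pr$ is
the projection along $X$.

\begin{lemma}
\label{lem:kernel}
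The following holds.
\begin{enumerate}
\item $\Phi_T(M)\cong K\circ M$. In particular,
$K'\circ K\cong\Delta_\cA$ and $K\circ K'\cong\Delta_\cB$.
\item $K$ is coherent over $\cB\boxtimes\cO_X$, and $K'$ is coherent
over $\cA\boxtimes\cO_Y$.
\item $\dim X=\dim Y$, and $K$ and $K'$ are holonomic.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j:U\to X$ be an affine open subset. The sections of $K$ over
$Y\times U$ form the module $K_U=\Phi(j_*j^*\cA)$. The functor
$\Phi\circ j_*$ is exact and commutes with direct sums. Applying it to
a free resolution of the $\cA(U)$-module $M(U)$ gives
$\Phi(j_*j^*M)=K_U\Lot_{\cA(U)}M(U)$. The first part follows by
applying this to the \v Cech resolution of $M$, locally over $T$.

The module $\Delta_\cA$ is coherent over $\cA\boxtimes\cO_X$, and the
equivalence $\Phi_X$ for $\cR=\cO_X$ preserves noetherian objects. This
proves the second part.

For the third part let $n=\dim X$ and $m=\dim Y$. Let $i:V\to Y$ and
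$j:U\to X$ be affine open subsets, and put $A=\cA(U)$. The sections of
$\mathcal Ext^r(K,\cB\boxtimes\cA^\op)$ over $V\times U$ are
\[
\Ext^r(K,\,i_*i^*\cB\boxtimes j_*j^*\cA^\op)
=\Ext^r(\Delta_\cA,\,\Psi(i_*i^*\cB)\boxtimes j_*j^*\cA^\op)
=\Ext^r_{A\otimes A^\op}(A,\,N\otimes A),
\]
where $N$ is the $A$-module of sections of $\Psi(i_*i^*\cB)$ over $U$.
The complex $\RHom_{A\otimes A^\op}(A,A\otimes A^\op)$ is concentrated
in degree $2n$. Its cohomology is the holonomic dual of $\Delta_\cA$.
This is the direct image of a flat line bundle on the diagonal, so it
is flat over $A$ on either side. Hence the groups above vanish for
$r\ne2n$.

It follows that the characteristic variety of $K$ has codimension $2n$
in $T^*(Y\times X)$. Bernstein's inequality gives $2n\le n+m$. The same
argument for $K'$ gives $2m\le n+m$. So $n=m$, and both modules are
holonomic.
\end{proof}

\subsection{The induced map in cohomology}
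\label{sec:coh}

Suppose now that $\cA=\cD_X$ and $\cB=\cD_Y$. Convolution is a
composition of inverse images, tensor products and direct images. So
$\Phi_T$ and $\Psi_T$ preserve holonomic modules, by
Lemma~\ref{lem:kernel}.

The ring $H^*(X)=\Ext^*(\cO_X,\cO_X)$ acts on every complex of
$\cD$-modules on $X\times T$ by tensor product. By Kashiwara's
equivalence, this action identifies $H^*(X)$ with
$\Ext^*(\Delta_\cA,\Delta_\cA)$, the Hochschild cohomology of the
category of $\cD_X$-modules. Convolution with $K$ on the left and on
the right are equivalences, and they send $\Delta_\cA$ and $\Delta_\cB$
to $K$. Therefore both maps
\[
H^*(X)\longrightarrow\Ext^*(K,K)\longleftarrow H^*(Y)
\]
are isomorphisms. Let $\phi:H^*(X)\to H^*(Y)$ be the resulting
isomorphism. It is the map induced by $\Phi$ in Hochschild cohomology.
By Lemma~\ref{lem:kernel}(1),
\begin{equation}
\label{eq:action}
\Phi_T(h\cdot\id_M)=\phi(h)\cdot\id_{\Phi_T(M)},\qquad h\in H^*(X),
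\end{equation}
and $\Phi_T$ commutes with the action of $H^*(T)$.

We also write $\Phi:K_0(X)\to K_0(Y)$ for the map induced on
Grothendieck groups of coherent $\cD$-modules.

\section{Morita equivalent quantizations over projective varieties}
\label{sec:result}

Throughout this section $\Phi:\Mod(\cD_{X,c})\to\Mod(\cD_Y)$ is an
equivalence and $n=\dim X=\dim Y$. We may assume that $n\ge1$.

\subsection{Dirac's condition}

\begin{proposition}
\label{prop:dirac}
The module $E=\Psi(\cO_Y)$ is a line bundle on $X$, and $c=c_1(E)$.
\end{proposition}

\begin{proof}
Put $\cA=\cD_{X,c}$. For a vector bundle $F$ on $X$ we have
\[
R\Gamma(X,F^*\otimes E)=\RHom(\Phi(\cA\otimes F),\cO_Y).
\]
The right hand side is finite dimensional. Indeed,
$\Phi(\cA\otimes F)$ is coherent, and
$\RHom(\cD_Y\otimes G,\cO_Y)=R\Gamma(Y,G^*)$ is finite dimensional for
every vector bundle $G$. Embed $X$ in a projective space and apply
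Beilinson's resolution of the diagonal there. It shows that $E$ is
coherent over $\cO_X$. Being an $\cA$-module, $E$ is then locally free,
of some rank $r\ge1$.

Let $\delta_y$ be the delta module at a point $y\in Y$, and put
$M=\Psi(\delta_y)$. This is the restriction of $K'$ to $X\times\{y\}$,
so it is holonomic. Thus $E^*\otimes M$ is an untwisted holonomic
module, and its characteristic cycle is $r$ times that of $M$. We have
\[
\RHom(\cO_X,E^*\otimes M)=\RHom(E,M)=\RHom(\cO_Y,\delta_y),
\]
which is one dimensional. By Theorem~\ref{thm:index} the Euler
characteristic of the left hand side is divisible by $r$. So $r=1$, and
the action on $E$ identifies $\cA$ with the sheaf of differential
operators on $E$.
\end{proof}

Tensor product with $E$ is an equivalence
$\Mod(\cD_X)\to\Mod(\cD_{X,c})$. After composing $\Phi$ with it, we may
and do assume for the rest of this section that
\begin{equation}
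\label{eq:normal}
c=0,\qquad\Phi(\cO_X)\cong\cO_Y.
\end{equation}

\subsection{The equivalence bimodule in positive characteristic}
\label{sec:modp}

Choose a finitely generated subring $S\subset\CC$, smooth over $\ZZ$,
over which $X$ and $Y$ have smooth projective models. We shall enlarge
$S$ finitely many times, and keep it smooth by localizing. Over $S$ and
its residue fields, $\cD$ denotes the enveloping algebra of the tangent
Lie algebroid. The letter $k$ stands for an algebraic closure of the
residue field at a closed point of $\Spec S$, and $p$ for its
characteristic.

\begin{lemma}
\label{lem:spread}
For a suitable $S$, the bimodules $K$ and $K'$ have models over $S$
whose fibres $K_k$ and $K'_k$ have the following properties, for every
$k$. They are coherent over $\cD_{Y_k}\boxtimes\cO_{X_k}$ and
$\cD_{X_k}\boxtimes\cO_{Y_k}$ respectively, their characteristic
varieties have dimension $2n$, and they are inverse to each other under
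convolution.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:kernel}(2), $K$ is a coherent
$\cD_Y\boxtimes\cO_X$-module together with an action of the vector
fields on $X$. These are finitely many data, so $K$ has a model $K_S$
with the same coherence property. Apply generic freeness to the graded
module of a good filtration. We may then assume that $K_S$ is flat over
$S$, and that the characteristic varieties of all its fibres have
dimension $2n$. The same holds for $K'$.

Resolve $K_S$, as a $\cD_Y\boxtimes\cO_X$-module, by modules induced
from vector bundles on $Y\times X$. Since $K'_S$ is coherent over
$\cD_X\boxtimes\cO_Y$ and $Y$ is proper, $K'_S\circ K_S$ has bounded
cohomology that is coherent over $\cD_X\boxtimes\cO_X$. Over $\CC$ this
complex is isomorphic to the diagonal bimodule. By coherence, the same
is true over $S$ after enlarging it. Likewise for $K_S\circ K'_S$.
These isomorphisms persist under base change to $k$.
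\end{proof}

Fix $k$. Let $X'$ be the Frobenius twist of $X_k$, and let
$\pi_X:Z_X=T^*X'\to X'$ be the projection. We identify the Picard
groups of $X_k$, $X'$ and $Z_X$. As $\pi_X$ is affine, an ample class
has positive degree on every proper curve in $Z_X$, over any extension
field of $k$.

By \cite[Thm.~2.2.3]{BMR}, $\cD_{X_k}$ is an Azumaya algebra $\cA_k$ of
rank $p^{2n}$ over its centre $\cO_{Z_X}$. For a closed point
$z\in Z_X$, let $S_z$ be the simple $\cA_k$-module supported at $z$. We
use the same notation for $Y$. We regard $K_k$ as a coherent sheaf on
$Z_X\times Z_Y$ and put
\[
W=\supp K_k\subset Z_X\times Z_Y.
\]
Convolution with $K_k$ and $K'_k$ is again denoted by $\Phi$ and
$\Psi$.

\begin{lemma}
\label{lem:support}
The following holds.
\begin{enumerate}
\item $\dim W\le2n$, the support of $K'_k$ is also $W$, and $W$ is
proper over both $Z_X$ and $Z_Y$.
\item Let $U_X\subset Z_X$ and $U_Y\subset Z_Y$ be the open sets over
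which $W$ has finite fibres. They are nonempty. Over either of them,
$W$ is the graph of an isomorphism $\psi:U_X\to U_Y$, and $K_k$ is a
vector bundle of rank $p^{2n}$ on this graph.
\end{enumerate}
\end{lemma}

\begin{proof}
The graded algebra of $\cD$ is finite over that of its centre. So the
support of a coherent module and its characteristic variety have the
same dimension, and $\dim W=2n$.

The coherence property of $K_k$ says that its direct image under the
affine map $Z_X\times Z_Y\to X'\times Z_Y$ is coherent. Hence $W$ is
finite over $X'\times Z_Y$, and proper over $Z_Y$. Similarly
$\supp K'_k$ is proper over $Z_X$. Thus $\Phi$ and $\Psi$ are inverse
equivalences between the bounded derived categories of coherent
modules. A closed point $(z,w)$ lies in $W$ if and only if
$w\in\supp\Phi(S_z)$, that is, if and only if
\[
\RHom(\Phi(S_z),S_w)=\RHom(S_z,\Psi(S_w))
\]
is nonzero. The second expression is nonzero exactly when
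$(z,w)\in\supp K'_k$. This proves the first part.

Since $\dim W\le2n$, the set $U_X$ is nonempty. For $z\in U_X$, the
complex $\Phi(S_z)$ has finite support, only scalar endomorphisms, and
no negative self-extensions. Such a complex is a shift of a simple
module $S_w$ \cite[Lem.~4.5]{Huy06}. To apply this statement, split the
Azumaya algebra over the completed local rings. The shift is zero
because $H^0(\Phi(S_z))=K_k\otimes_{\cA_k}S_z\neq0$.

Hence $K_k$ is flat over $U_X$. After splitting both algebras \'etale
locally, its fibres have length one. So it is a line bundle on the
graph of a morphism $\psi:U_X\to Z_Y$, cf.\ \cite[Cor.~5.23]{Huy06}.
Before splitting, it has rank $p^n\cdot p^n$. Finally
$\Psi(S_{\psi(z)})=S_z$, so $\psi(z)\in U_Y$. The same argument for
$\Psi$ gives the inverse of $\psi$.
\end{proof}

Let $\Gamma\subset W$ be the closure of the graph of $\psi$. It is the
only component of $W$ that dominates $Z_X$ or $Z_Y$.

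\subsection{The action on divisors}
\label{sec:div}

Let $\cF$ be a bounded complex of coherent $\cA_k$-modules whose
support is not all of $Z_X$. We call such a complex \emph{torsion}, and
put
\[
\Div\cF=\sum_D\sum_i(-1)^i\,
\mathrm{length}_{\cO_{Z_X,D}}H^i(\cF)_D\cdot D,
\]
where $D$ runs over the prime divisors of $Z_X$. The determinant of the
underlying complex of $\cO$-modules is $\cO(\Div\cF)$, and its
canonical rational section is compatible with dominant pull-backs
\cite{KM}. By Lemma~\ref{lem:support}, $\Phi$ preserves the generic
rank over $\cO$, and it preserves torsion complexes.

Let $D$ be a prime divisor of $Z_Y$. Since $\Gamma$ is proper over
$Z_Y$, the map $\psi^{-1}$ extends to a morphism
$\Spec\cO_{Z_Y,D}\to Z_X$. For a divisor $G$ on $Z_X$, let $v_D(G)$ be
the order of its pull-back. It is nonnegative if $G$ is effective.

The fibre of $W$ over the generic point of $D$ is proper and has
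dimension at most one. Define an effective $1$-cycle
\[
C_D=p^{-2n}\sum_Cm_C\,C,
\]
where $C$ runs over the one dimensional components of this fibre, and
$m_C>0$ is the length of $K_k$ at the generic point of $C$. Then
\begin{equation}
\label{eq:CD}
C_D\ne0\quad\Longleftrightarrow\quad D\cap U_Y=\emptyset.
\end{equation}
We define a linear map on $\QQ$-divisors by
\begin{equation}
\label{eq:sharp}
\Phi_\#G=\sum_D\bigl(v_D(G)+G\cdot C_D\bigr)\,D,
\end{equation}
where degrees are taken over the function field of $D$. This map
preserves linear equivalence. The map $\Psi_\#$ is defined in the same
way.

\begin{lemma}
\label{lem:div}
For every torsion complex $\cF$ one has
$\Div\Phi(\cF)=\Phi_\#\Div\cF$. Consequently $\Psi_\#\Phi_\#G=G$ for
every divisor $G$ on $Z_X$.
\end{lemma}

\begin{proof}
Fix a prime divisor $D$ of $Z_Y$ and put $R=\cO_{Z_Y,D}$. We work on
$Z_X\times\Spec R$. There the support of $K_k$ consists of the section
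$\Gamma_R\cong\Spec R$ and the curves $C$. For a complex with proper
support in the closed fibre, let $\chi$ be the alternating sum of the
$R$-lengths of its hypercohomology groups. The coefficient of $D$ in
$\Div\Phi(\cF)$ is $\chi(\cT)$, where $\cT=K_k\Lot_{\cA_k}\cF$.

We first tensor over $\cO$ instead. Put $G=\Div\cF$. The number
$\chi(\cG\Lot_\cO\cF)$ is additive in coherent sheaves $\cG$ supported
on $W$. Since $\cF$ has rank zero, it vanishes when $\cG$ is supported
at a closed point. It equals $G\cdot C$ for $\cG=\cO_C$, by
Riemann--Roch, and it equals $v_D(G)$ for $\cG=\cO_{\Gamma_R}$.
Therefore
\begin{equation}
\label{eq:chi}
\chi(K_k\Lot_\cO\cF)=p^{2n}\bigl(v_D(G)+G\cdot C_D\bigr).
\end{equation}

Since $\cA_k$ is Azumaya, there is an isomorphism of complexes of
$\cO$-modules
\[
K_k\Lot_\cO\cF\cong\cT\otimes_\cO\cA_k.
\]
The left hand side has multiplicity zero along each curve $C$, again
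because $\cF$ has rank zero. So the same holds for $\cT$, and the class
of $\cT$ is a combination of closed points. Tensoring such a class with
a vector bundle multiplies $\chi$ by the rank. Thus
$\chi(K_k\Lot_\cO\cF)=p^{2n}\chi(\cT)$, and \eqref{eq:chi} gives the
first claim. For the second, take $\cF=\cA_k\otimes\cO_G$ with $G$
prime.
\end{proof}

The map $\Phi_\#$ could depend on $k$. The next result shows that on
divisor classes coming from $X$ it is given by the map $\phi$ of
Section~\ref{sec:coh}.

\begin{proposition}
\label{prop:compare}
Let $L$ be a line bundle on $X$. Then $\phi(c_1(L))$ is the Chern class
of an element $N\in\Pic(Y)_\QQ$. One can choose $N$ and $S$ so that
$\Phi_\#(L_k)=N_k$ in $\Pic(Y_k)_\QQ$ for every $k$.
\end{proposition}

\begin{proof}
We first work over $k$. The module $\cD_{X_k}\otimes F$ has rank
$p^{2n}\rk F$ over $\cO_{Z_X}$. So $\Phi:K_0(X_k)\to K_0(Y_k)$
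preserves the rank.

A class $y\in K_0(X_k)$ of rank zero is a combination of classes
$[\cO_V]$ of proper subvarieties. If $V$ has codimension at least two,
then $\Div(\cD\otimes\cO_V)=0$. If $V$ is a divisor with local equation
$f$, then $f^p$ is central and is a local equation of
$\pi_X^{-1}(V')$. Moreover $\cD/\cD f^p$ is an iterated extension of
$p$ copies of $\cD/\cD f$. Hence
\[
\Div(\cD\otimes\cO_V)=p^{2n-1}\,\pi_X^{-1}(V').
\]
So the determinant of $\cD\otimes y$ on $Z_X$ is $p^{2n-1}c_1(y)$. The
same holds on $Y_k$, and Lemma~\ref{lem:div} gives
\begin{equation}
\label{eq:c1}
c_1(\Phi y)=\Phi_\#c_1(y)\qquad\text{whenever }\rk y=0.
\end{equation}

We return to $\CC$. Let $\tau_X$ be the class of
Theorem~\ref{thm:cyclic}. Choose $x_0,x_1\in K_0(X)_\QQ$ with
\[
\ch(x_0)\,\tau_X=1,\qquad\ch(x_1)\,\tau_X=c_1(L)
\]
in the rational Chow ring. Then $x_0$ has rank one, while $x_1$ has
rank zero and $c_1(x_1)=c_1(L)$. Enlarge $S$ so that $x_0$, $x_1$ and
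their images under $\Phi$ are defined over $S$, compatibly with
convolution by $K_S$. Specializing, we find that $\Phi x_0$ has rank
one and $\Phi x_1$ has rank zero. So the constant $\mu$ of
Lemma~\ref{lem:graded} is $1$, and that lemma gives
$\phi(c_1(L))=c_1(\Phi x_1)$ in $H^2(Y)$. Take $N=\det\Phi x_1$ and
apply \eqref{eq:c1} to $x_1$.
\end{proof}

Applied to $\Phi$ and to $\Psi$, the proposition shows that $\phi$
restricts to an isomorphism $\NS(X)_\QQ\to\NS(Y)_\QQ$.

\subsection{Preservation of the ample cone}

The following step uses both \eqref{eq:normal} and the fact that $\Phi$
is an equivalence of abelian categories.

\begin{proposition}
\label{prop:ample}
The maps $\phi$ and $\phi^{-1}$ send ample classes to ample classes.
\end{proposition}

\begin{proof}
Let $h\in\NS(X)_\QQ$ and $h_1\in\NS(Y)_\QQ$ be ample. Let $C\subset Y$
be an irreducible curve, with normalization $\widetilde C$. Map
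$\widetilde C$ diagonally to $Y\times Y$, and let $P$ be the direct
image of the $\cD$-module $\cO_{\widetilde C}$. This is the
intersection cohomology module of the diagonal copy of $C$, so it is
simple and holonomic. Put
\[
Q=\Psi_Y(P)\in\Mod(\cD_{X\times Y}).
\]
Since $\Psi_Y$ is an equivalence of abelian categories, $Q$ is simple.
It is holonomic by Section~\ref{sec:coh}.

By \eqref{eq:normal} we have
$\Psi_Y(\cO_{Y\times Y})\cong\cO_{X\times Y}$. Hence
\begin{equation}
\label{eq:curve}
\Ext^{2n+j}(\cO_{X\times Y},Q)\cong\Ext^{2n+j}(\cO_{Y\times Y},P)
\cong H^{1+j}(\widetilde C).
\end{equation}
For rational $t>0$, the class $\eta=\pr_X^*h+t\,\pr_Y^*h_1$ is ample on
$X\times Y$. By \eqref{eq:action}, its action on the left hand side of
\eqref{eq:curve} corresponds to the action of
$\pr_1^*\phi(h)+t\,\pr_2^*h_1$ in the middle term. Since $P$ is
supported on the diagonal, this is the cup product with $\phi(h)+th_1$
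on $H^*(\widetilde C)$.

Theorem~\ref{thm:HL}, applied to $Q$ with $j=1$, shows that this cup
product is an isomorphism $H^0(\widetilde C)\to H^2(\widetilde C)$.
Thus
\[
\phi(h)\cdot C+t\,h_1\cdot C\ne0\qquad\text{for all rational }t>0.
\]
The number $\phi(h)\cdot C$ is rational and $h_1\cdot C>0$. It follows
that $\phi(h)\cdot C\ge0$.

So $\phi$ maps the ample cone of $X$ into the nef cone of $Y$. A linear
isomorphism is open, so the image lies in the interior of the nef cone.
By Kleiman's theorem this is the ample cone. The same argument applies
to $\Psi$.
\end{proof}

\subsection{The classification}

\begin{theorem}
\label{thm:main}
Let $X$ and $Y$ be smooth connected projective complex varieties, and
let $c\in F^1H^2(X,\CC)$. Then $\cD_{X,c}$ is Morita equivalent to
$\cD_Y$ if and only if $X\cong Y$ and $c$ is integral.
\end{theorem}

\begin{proof}
If $c=c_1(L)$, tensor product with $L$ is an equivalence
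$\Mod(\cD_X)\to\Mod(\cD_{X,c})$. Conversely, let $\Phi$ be an
equivalence. By Proposition~\ref{prop:dirac} the class $c$ is integral,
and we may assume \eqref{eq:normal}.

Fix very ample line bundles $L$ on $X$ and $L_1$ on $Y$. By
Propositions~\ref{prop:compare} and \ref{prop:ample}, there is an ample
$N\in\Pic(Y)_\QQ$ with $\Phi_\#(L_k)=N_k$ for every $k$. Replacing $L$
by a power, we may assume that $N$ is a line bundle. In the same way
$\Psi_\#(L_{1,k})$ is the specialization of an ample class. Enlarge $S$
so that all these classes remain ample, and $L$ and $L_1$ very ample,
on all fibres. Fix $k$.

\emph{The complements of $U_X$ and $U_Y$ have codimension at least
two.} The complement of $U_X$ contains only finitely many prime
divisors. Let $G$ be the pull-back to $Z_X$ of a member of $|L_k|$,
chosen so that $G$ contains none of them. The divisor $G_1=\Phi_\#G$ is
effective by \eqref{eq:sharp}, and its class is ample. By
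Lemma~\ref{lem:div},
\[
G=\Psi_\#G_1=\sum_D\bigl(v_D(G_1)+G_1\cdot C_D\bigr)\,D,
\]
where $D$ now runs over the prime divisors of $Z_X$. If such a $D$ did
not meet $U_X$, then $C_D\ne0$ by \eqref{eq:CD}. Its coefficient would
then be positive, contrary to the choice of $G$. The same argument with
$L_1$ applies to $U_Y$.

\emph{The map $\psi$ extends to an isomorphism $Z_X\to Z_Y$.} By the
first step, $\Phi_\#$ is the strict transform under $\psi$. So after
passing to multiples, $\psi$ identifies $L_k|_{U_X}$ with
$N_k|_{U_Y}$, and both line bundles are globally generated. Let
$a:\widetilde\Gamma\to Z_X$ and $b:\widetilde\Gamma\to Z_Y$ be the
projections from the normalization of $\Gamma$. They are proper and
birational. Sections extend across subsets of codimension two, so $L_k$
on $Z_X$ and $N_k$ on $Z_Y$ have the same global sections. These
generate both $a^*L_k$ and $b^*N_k$. Therefore the given identification
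extends to an isomorphism $a^*L_k\cong b^*N_k$.

A curve contracted by $a$ would have degree zero for $a^*L_k$. It would
map finitely to $Z_Y$, so it would have positive degree for $b^*N_k$.
Hence there is no such curve. Thus $a$ is finite and birational onto a
smooth variety, so it is an isomorphism. The same holds for $b$.

\emph{The varieties $X_k$ and $Y_k$ are isomorphic.} Let
$f:X'\to Y'$ be the restriction of $\pi_Y\circ\psi$ to the zero
section. Define $g:Y'\to X'$ in the same way from $\psi^{-1}$. Then
$f^*N_k=L_k$ and $g^*L_k=N_k$, so $f$ and $g$ are finite. The top
intersection numbers satisfy
\[
L_k^n=\deg f\cdot N_k^n,\qquad N_k^n=\deg g\cdot L_k^n.
\]
Hence $f$ has degree one and is an isomorphism. Since $k$ is perfect,
undoing the Frobenius twist gives an isomorphism $X_k\to Y_k$ under
which the original bundles $L_k$ and $N_k$ correspond numerically.

\emph{The varieties $X$ and $Y$ are isomorphic.} The graph of this
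isomorphism has Hilbert polynomial $t\mapsto\chi(X,L^{2t})$ with
respect to $L\boxtimes N$, and this does not depend on $k$. The scheme
of isomorphisms $X_S\to Y_S$ whose graphs have this Hilbert polynomial
is of finite type over $S$. Its image in $\Spec S$ is constructible and
contains all closed points, so it contains the generic point. Hence
this scheme has a $\CC$-point over the inclusion $S\subset\CC$.
\end{proof}

\begin{corollary}
\label{cor:gabriel}
Two smooth projective complex varieties are isomorphic if and only if
their abelian categories of coherent $\cD$-modules are $\CC$-linearly
equivalent.
\end{corollary}

\section{Application}
\label{sec:applic}

\subsection{Magnetic monopoles at a fixed value of Planck's constant}

Regard $X$ as a configuration space and $\beta\in F^1H^2(X)$ as the
class of a magnetic field. For a particle of unit charge and
$\hbar\ne0$, the algebra of observables is $\cD_{X,c}$ with
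$c=\beta/2\pi\hbar$. Theorem~\ref{thm:main} gives the following
counterpart of \cite[Sect.~4.2]{BW}.

\begin{corollary}
The quantization of $T^*X$ in the field $\beta$ is Morita equivalent to
the field-free quantization of $T^*Y$ if and only if $X\cong Y$ and
$\beta/2\pi\hbar$ is integral.
\end{corollary}

So a monopole that violates Dirac's condition cannot be removed by any
Morita equivalence, even one that mixes positions with momenta or
changes the configuration space. The theorem can also be stated in
terms of a relative class, as in the formal theory.

\begin{corollary}
\label{cor:relative}
Suppose that one of $c\in F^1H^2(X)$ and $c'\in F^1H^2(Y)$ is integral.
Then $\cD_{X,c}$ and $\cD_{Y,c'}$ are Morita equivalent if and only if
there is an isomorphism $f:X\to Y$ such that $c-f^*c'$ is integral.
\end{corollary}

\subsection{Radon and Fourier transforms}
\label{sec:limits}

Three classical equivalences show that the hypotheses cannot be
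dropped. They are not used in the proofs above.

\begin{remark}
\emph{Derived categories do not suffice.} Let $V$ be a vector bundle on
a smooth projective variety. Consider the fibrewise Radon transform
whose kernel is the direct image of $\cO$ from the complement of the
incidence divisor. It is an equivalence between the derived categories
of $\cD$-modules on $\PP(V)$ and on $\PP(V^*)$, see \cite{DE}. For the
tautological quotient bundle on $\PP^3$, these are the varieties of
flags in $\CC^4$ of types $(1,2)$ and $(1,3)$. They are not isomorphic,
so by Corollary~\ref{cor:gabriel} their abelian categories of
$\cD$-modules are inequivalent. The Radon transform is not exact, and
the proof breaks down at Proposition~\ref{prop:ample}.
\end{remark}

\begin{remark}
\emph{Projectivity is needed.} Let $L$ be a line bundle of positive
degree on a projective curve. The fibrewise Fourier transform is an
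equivalence between the abelian categories of $\cD$-modules on the
total spaces of $L$ and $L^{-1}$. Only the second of these surfaces has
nonconstant regular functions.
\end{remark}

\begin{remark}
\emph{One of the two twists must be integral.} Let $X=\PP^1$ and
$2c\notin\ZZ$. By the localization theorem of Beilinson and Bernstein,
$\Mod(\cD_{X,c})$ and $\Mod(\cD_{X,-c-2})$ are both equivalent to the
category of modules over the same quotient of $U(\mathfrak{sl}_2)$, see
\cite{Hod}. The relative class $2c+2$ is not integral.
\end{remark}

\appendix

\section{Holonomic modules}
\label{app:hol}

We use two global results on holonomic modules over a smooth projective
variety $T$ of dimension $d$. Neither requires regular singularities.
Recall that $\Ext^{d+j}(\cO_T,M)$ is the $j$-th de Rham cohomology
group of $M$, indexed so that it is centred at $j=0$. The first result
is the index formula of Kashiwara and Dubson, in the algebraic form of
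\cite{Lau}.

\begin{theorem}
\label{thm:index}
Let $M$ be a holonomic $\cD_T$-module. Up to a sign, the Euler
characteristic of $\RHom(\cO_T,M)$ is the intersection number of the
characteristic cycle of $M$ with the zero section of $T^*T$.
\end{theorem}

The second is the hard Lefschetz theorem conjectured by Kashiwara and
proved by Mochizuki \cite[Chap.~19]{Moc}. We need it only for the map
from $T$ to a point.

\begin{theorem}
\label{thm:HL}
Let $M$ be a semisimple holonomic $\cD_T$-module, and let
$\eta\in\NS(T)_\QQ$ be ample. Then for every $j\ge0$,
\[
\eta^j:\Ext^{d-j}(\cO_T,M)\longrightarrow\Ext^{d+j}(\cO_T,M)
\]
is an isomorphism.
\end{theorem}

\section{Cyclic homology and the algebraic index theorem}
\label{app:cyc}

Let $\cC_X$ be the dg category of bounded complexes of coherent
$\cD_X$-modules, and let $n=\dim X$. We write $HH$, $HC^-$ and $HP$ for
its Hochschild, negative cyclic and periodic cyclic homology.

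\begin{theorem}
\label{thm:cyclic}
There are isomorphisms $HH_j(\cC_X)\cong H^{2n-j}(X)$ and
$HP_0(\cC_X)\cong H^{\mathrm{even}}(X)$ with the following properties.
\begin{enumerate}
\item The action of $HH^*(\cC_X)=H^*(X)$ on $HH_*(\cC_X)$ is the cup
product.
\item The map $HC^-_{2n-2i}\to HP_{2n-2i}\cong HP_0$ is injective, with
image $\bigoplus_{j\le i}H^{2j}(X)$. The map
$HC^-_{2n-2i}\to HH_{2n-2i}$ is the projection onto $H^{2i}(X)$.
\item The Chern character of $\cD_X\otimes F$ in $HP_0(\cC_X)$ is
$\ch(F)\,\tau_X$, where $\tau_X$ is a Todd class.
\end{enumerate}
\end{theorem}

This combines known results. By localization and Zariski descent, the
Hochschild complex of $\cC_X$ is the hypercohomology of the sheafified
Hochschild complex of $\cD_X$, as in \cite{Kel}. The latter is the de
Rham complex shifted by $2n$ \cite{Wod,Bry}. In the analytic topology
it has a single nonzero cohomology sheaf, so the circle action on it is
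trivial. This gives (1) and (2). Part (3) is the algebraic index
theorem of Bressler, Nest and Tsygan \cite{BNT}.

Conventions differ in the choice of $\tau_X$ and by universal constants
in each degree. This does not affect the argument. We use only that
$\tau_X$ is a rational polynomial in the Chern classes of $X$ with
constant term $1$.

\begin{lemma}
\label{lem:graded}
Let $\Phi:\Mod(\cD_X)\to\Mod(\cD_Y)$ be an equivalence. There is a
constant $\mu\ne0$ such that the following holds for
$x\in K_0(X)_\QQ$.
\begin{enumerate}
\item If $\ch(x)\tau_X=1$, then $\rk\Phi x=\mu$.
\item If $\ch(x)\tau_X=h\in H^2(X)$ and $\rk\Phi x=0$, then
$c_1(\Phi x)=\mu\,\phi(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equivalence induces a quasi-equivalence $\cC_X\to\cC_Y$. Hence it
induces isomorphisms $\Phi_*$ of all the homology groups, compatible
with the maps between them, with Chern characters and with the action
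of Hochschild cohomology. On $HH_{2n}=H^0$, the map $\Phi_*$ is
multiplication by some $\mu\ne0$. By Theorem~\ref{thm:cyclic}(1), on
$HH_{2n-2}=H^2$ it is $\mu\phi$. By Theorem~\ref{thm:cyclic}(2), on
$HP_0$ we therefore have
\[
\Phi_*(1)=\mu,\qquad\Phi_*(h)\in\mu\,\phi(h)+H^0(Y).
\]
By Theorem~\ref{thm:cyclic}(3),
$\Phi_*(\ch(x)\tau_X)=\ch(\Phi x)\tau_Y$. Now compare the components of
degree $0$ and $2$.
\end{proof}

\end{document}
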